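\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\homs}{\#\mathsf{Hom}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Start}{\mathsf{Start}}
\newcommand{\Goal}{\mathsf{Goal}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Inp}{\mathsf{In}}
\newcommand{\Lev}{\mathsf{Lev}}
\newcommand{\Mov}{\mathsf{Mov}}

\title{Relational Weisfeiler--Leman Is Optimal:\\ Unconditional Time Lower Bounds with the Exact Exponent}
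\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-dimensional Weisfeiler--Leman algorithm ($k$-WL) decides homomorphism indistinguishability over the graphs of treewidth at most $k$. Aivasiliotis, Chen, G\"obel, Lanzinger, Roth, and Schneider [arXiv'26] introduced its counterpart for generalised hypertreewidth, $k$-dimensional relational colour refinement ($k$-RCR). It runs in time $O(m^k\log m)$ on structures with $m$ tuples, and they left open whether the exponent has to grow linearly with $k$. For $k$-WL, a recent manuscript of OpenAI gives an unconditional lower bound of $n^{ck}$, for some constant $c>0$ and all sufficiently large $k$.

In this work, we determine the exponent for $k$-RCR exactly. For every $k\geq2$, every deterministic word-RAM algorithm that decides $k$-RCR-equivalence needs time $m^k/(\log m)^{O(1)}$, already on simple uncoloured graphs. The bound rests on no complexity assumption and is not restricted to refinement algorithms. We obtain it by showing that the problem is complete for random-access time $\tO(n^k)$ under quasi-linear reductions.

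The same construction shows that $k$-WL-equivalence needs time $n^{k-1}/(\log n)^{O(1)}$ for every $k\geq3$, even on sparse graphs. The optimal exponent of this problem therefore lies between $k-1$ and $k+1$. We derive corresponding bounds for local consistency and for the Lasserre hierarchy with non-negativity constraints.
\end{abstract}

\section{Extended Abstract}

The Weisfeiler--Leman algorithm~\cite{WL,CFI} is the standard combinatorial test for non-isomorphism of graphs. In dimension $k$, it refines a colouring of the $k$-tuples of vertices until the colouring is stable, and then compares the sizes of the colour classes in the two graphs. This takes time $O(n^{k+1}\log n)$ on graphs with $n$ vertices~\cite{IL}. The resulting equivalence relation also arises in counting logic, in linear programming hierarchies and in the theory of graph neural networks. In all of these settings, the obstacle to using a larger $k$ is the cost of handling $n^k$ tuples.

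\paragraph*{Refinement and Homomorphism Counts}
Two structures are \emph{homomorphism indistinguishable} over a class of patterns if every pattern in the class has equally many homomorphisms to both. This notion describes $k$-WL without reference to any algorithm.

\begin{theorem}[\cite{Dvorak,DGR}]\label{thm:DGR}
For $k\geq1$, two graphs are indistinguishable by $k$-WL if and only if they are homomorphism indistinguishable over the graphs of treewidth at most $k$.
\end{theorem}

For relational structures, the role of treewidth is commonly taken by generalised hypertreewidth. Extending the case $k=1$, due to Scheidt and Schweikardt~\cite{SS}, Aivasiliotis et al.\ found the refinement algorithm that belongs to this measure.

\begin{theorem}[\cite{ACGLRS}]\label{thm:source}
Fix a signature and $k\geq1$. Two structures without isolated elements are indistinguishable by $k$-RCR if and only if they are homomorphism indistinguishable over the connected structures of generalised hypertreewidth at most $k$. The algorithm runs in time $O(m^k\log m)$ on structures with $m$ tuples.
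\end{theorem}

\paragraph*{Towards Optimality}
Since these relations have descriptions that do not mention tuples of dimension $k$, one may hope to decide them much faster by other means. Lower bounds on the number of refinement rounds, such as the bound $\Omega(n^{k/2})$ of Grohe, Lichter, Neuen, and Schweitzer~\cite{GLNS}, do not exclude this. Neither does Grohe's P-completeness theorem~\cite{Grohe}.

Bounds against all algorithms can be derived from the time hierarchy theorem, an approach that goes back to Adachi, Iwata, and Kasai~\cite{AIK}. Berkholz~\cite{Berkholz} used it to show that the existential $p$-pebble game cannot be decided in time $O(n^{(p-3)/12})$. A recent manuscript of OpenAI~\cite{OpenAI} shows that $k$-WL-equivalence needs time $n^{ck}$, for an absolute constant $c>0$ and all sufficiently large $k$. Aivasiliotis et al.\ cite that result as an indication that the exponent of $k$-RCR might have to be linear in $k$, but they state no lower bound.

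These results leave the central algorithmic question open. They are compatible with $2$-RCR-equivalence being decidable in almost linear time, and with a general method that divides the exponent of $k$-RCR and $k$-WL by a constant factor.

\subsection{Our Results}
We rule out both possibilities. All algorithms are deterministic and run on a word RAM with logarithmic word length (see Section~\ref{sec:prelims}). The \emph{size} of a graph is its number of vertices plus its number of edges. We say that a problem \emph{requires time $\tOm(m^d)$} if there is a constant $C$ such that every algorithm for it takes, for every sufficiently large $m$, more than $m^d/(\log m)^C$ steps on some input of size at most $m$. A problem is \emph{hard for time $\tO(n^d)$} if every language decidable in that time has a many-one reduction to it that runs in time $\tO(n)$.

\begin{theorem}[Main Theorem]\label{thm:main}
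Fix $k\geq2$. Deciding whether $k$-RCR distinguishes two simple graphs is complete for time $\tO(n^k)$, and it requires time $\tOm(m^k)$.
\end{theorem}

Thus $k$-RCR is an optimal algorithm for homomorphism indistinguishability over generalised hypertreewidth at most $k$, up to a polylogarithmic factor. Tight polynomial lower bounds are usually conditional on a hypothesis of fine-grained complexity. This one is unconditional, and it starts with a quadratic bound at $k=2$.

For the classical algorithm, we determine the exponent up to an additive constant.

\begin{theorem}\label{thm:WL}
Fix $k\geq3$. Deciding whether $k$-WL distinguishes two simple graphs is hard for time $\tO(n^{k-1})$, and it requires time $\tOm(m^{k-1})$.
\end{theorem}

Since $m$ counts vertices and edges, the bound holds in particular in terms of the number of vertices. It replaces the exponent $ck$ of~\cite{OpenAI} by $k-1$, against the upper bound $k+1$. The construction also applies to several related tests.

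\begin{theorem}\label{thm:further}
The following problems require the stated time.
\begin{enumerate}
\item For $k\geq2$, equivalence under the fractional variant $k$-frac-RCR of~\cite{ACGLRS}: time $\tOm(m^k)$.
\item For $k\geq2$, the existential $k$-cover game with a suitable fixed target: time $\tOm(m^k)$.
\item For $p\geq4$, the existential $p$-pebble game, that is, strong $p$-consistency, with a suitable fixed target: time $\tOm(m^{p-2})$.
\item For $t\geq2$, feasibility of the level-$t$ Lasserre relaxation of graph isomorphism with non-negativity constraints: time $\tOm(m^t)$.
\end{enumerate}
\end{theorem}

The third item raises Berkholz's exponent from $(p-3)/12$ to $p-2$. For a fixed target, the usual propagation algorithm has exponent $p$.

\subsection{The Relational Weisfeiler--Leman Algorithm}\label{sec:rcr}
We recall the algorithm of~\cite{ACGLRS}, although our lower bound uses it only through Theorem~\ref{thm:source}. A \emph{flat tuple} is a concatenation of at most $k$ tuples of the structure. For flat tuples $s,t$, let $\mathsf{stp}(s,t)=\{(i,j)\mid s[i]=t[j]\}$. The initial colour of $t$ consists of $\mathsf{stp}(t,t)$ and the set of relations containing $t$. Each round appends to the colour of $t$ the multiset of pairs $(\mathsf{stp}(t,s),\text{colour of }s)$, taken over all flat tuples $s$ that share an element with $t$.

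The implementation in~\cite{ACGLRS} runs the algorithm for $k=1$ on an auxiliary structure whose tuples are the flat tuples. Running it on the disjoint union of two such auxiliary structures decides equivalence in time $O(m^k\log m)$. This is the upper bound in Theorem~\ref{thm:main}.

\subsection{Technical Overview}
We have to encode a computation of $n^k$ steps by two graphs of size $\tO(n)$. No stage of the reduction may lose a polynomial factor. The two halves of the proof meet at the following kind of succinct Horn formula.

\begin{definition}[Cube program]
Let $d,\ell\geq1$ and $\KK=\FF_2^\ell$. A \emph{box} is a set $D_1\times\dots\times D_d\subseteq\KK^d$, given by the bit tables of its factors. A \emph{cube program} $\Pi$ of dimension $d$ has finitely many predicates, each with a box as its domain. An \emph{atom} is an expression $P(a)$ with $a$ in the domain of $P$. The program has finitely many rules
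\[
P_1(a+\delta_1)\wedge P_2(a+\delta_2)\ \longrightarrow\ P_3(a),\qquad \delta_1,\delta_2\in\KK^d,
\]
and a rule applies at every $a$ for which all three expressions are atoms. There are two distinguished predicates $\Start$ and $\Goal$ with domain $\{0\}$, and $\Goal$ occurs in no premise. The program \emph{accepts} if $\Goal(0)$ is derivable from $\Start(0)$. Its \emph{size} $|\Pi|$ is $2^\ell$ times the number of predicates and rules.
\end{definition}

\begin{theorem}\label{thm:RAM}
Fix $d\geq1$ and a RAM $M$ with polylogarithmic word length that runs in time $\tO(n^d)$. Given $x\in\{0,1\}^n$, one can compute in time $\tO(n)$ a cube program of dimension $d$ and size $\tO(n)$, with $2^\ell\geq n$, that accepts if and only if $M$ accepts $x$.
\end{theorem}

The patterns that detect acceptance have a simple shape.

\begin{definition}[Strand tree]
Take a tree $Z$ with at least one edge. Replace every node $u$ by a \emph{column} of $k$ vertices $u_1,\dots,u_k$, and every edge $uv$ by the edges $u_1v_1,\dots,u_kv_k$. Then collapse the columns of some leaves to one vertex each, so that at least one column is collapsed and at least one is not. The resulting connected graph is a \emph{$k$-strand tree}.
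\end{definition}

\begin{theorem}\label{thm:graphs}
Fix $k\geq2$ and $1\leq d\leq k$. Given a cube program $\Pi$ of dimension $d$ with $2^\ell\geq k$, one can compute in time $\tO(|\Pi|)$ simple graphs $X_0,X_1$ without isolated vertices that have the following properties.
\begin{enumerate}
\item If $\Pi$ accepts, then $\homs(F,X_0)\neq\homs(F,X_1)$ for some $k$-strand tree $F$.
\item If $\Pi$ does not accept, then $\homs(F,X_0)=\homs(F,X_1)$ for every graph $F$ with a tree decomposition in which
\begin{enumerate}
\item[(a)] every bag has fractional edge cover number less than $k+1$, or
\item[(b)] every bag has at most $2k-d$ vertices, and adjacent bags share at most $k$ vertices.
\end{enumerate}
\end{enumerate}
\end{theorem}

For $k$-RCR we use (a) with $d=k$, and for $k$-WL we use (b) with $d=k-1$.

\paragraph*{The central construction}
An address $(a_1,\dots,a_k)$ is represented by $k$ vertices, one in each of $k$ \emph{strands}, and the vertex in strand $j$ stores only $a_j$. Each of these vertices carries an additive share of a value that belongs to the address. All steps of strand $j$ that implement the same rule are tied to one common vertex, which stores no address at all. This keeps the graphs small.

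The price is that many addresses use the same vertices, so a pattern might carry information from one address to an unrelated one. We show that it cannot. A separator of the pattern that misses a strand reveals nothing about the value. A bag that is covered by $k$ edges and meets every strand has one edge per strand, so it can only move to a neighbouring address. A bag with $k+1$ vertices has a spare vertex, with which it could change one coordinate arbitrarily. To prevent this, we use only codewords as addresses, and we mask the shares so that every non-codeword reveals nothing.

\paragraph*{Relation to earlier constructions}
Our graphs are parity lifts in the tradition of Cai, F\"urer, and Immerman~\cite{CFI}, and the idea of compressing such graphs is from~\cite{GLNS}. The closest work is~\cite{OpenAI}. It already contains an intermediate consistency problem on product addresses that is essentially our notion of a network, the reading of a value as a sum over $k$ blocks, the use of long subdivisions, and the diagonalisation at every input length. Its blocks store two coordinates each, so an alphabet of size $q$ gives $O(q^2)$ blocks and, after the removal of colours, $O(q^6)$ vertices. Moreover, it simulates one-tape machines. The compression to one coordinate per vertex and its analysis by codes and masks are the new ingredients here. We need no colours, thanks to a counting argument of Roberson~\cite{Roberson}.

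Theorem~\ref{thm:RAM} is a sharp form of the simulation of time by alternating space~\cite{CKS}. That circuits with cycles can simulate random access with polylogarithmic overhead is due to Heath, Kolesnikov, and Ostrovsky~\cite{HKO} and Heath~\cite{Heath}. We need a version whose wiring consists of a few translations of a cube, and we prove it in full.

\subsection{Future Work: The Exact Exponent of $k$-WL}
We do not close the gap between $k-1$ and $k+1$, and there is an obstacle to doing so by a hardness result of the same kind. The algorithm $k$-WL stabilises after $O(n^{k-1}\log n)$ rounds~\cite{GLN}, and each round takes polylogarithmic parallel time on polynomially many processors. Hardness for time $\tO(n^{k-1+\varepsilon})$ would therefore give every language in that class a parallel algorithm with time $\tO(n^{k-1})$ and polynomially many processors. No such general speed-up is known.

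We also leave open the Lasserre hierarchy without non-negativity constraints, and lower bounds against randomised algorithms.

\subsection{Organisation of the Paper}
Section~\ref{sec:prelims} fixes the definitions and the machine model. Section~\ref{sec:graphs} proves Theorem~\ref{thm:graphs}. Section~\ref{sec:RAM} proves Theorem~\ref{thm:RAM} and then deduces Theorems~\ref{thm:main} and~\ref{thm:WL}. Theorem~\ref{thm:further} is proved in Appendix~\ref{app:further}.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Notation}
We write $[k]=\{1,\dots,k\}$, and $\tO$ hides polylogarithmic factors. All vector spaces and linear maps are over $\FF_2$. Hidden constants may depend on $k$.

\paragraph*{Graphs as Relational Structures}
A simple graph is a structure with one symmetric and irreflexive binary relation. A pattern over this signature has no homomorphism to a simple graph if it has a loop. Otherwise it has the same homomorphisms to simple graphs, and the same decompositions, as its underlying undirected graph. We may thus assume that patterns are simple graphs as well.

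\paragraph*{Decompositions}
A \emph{tree decomposition} of a graph $F$ assigns a bag $\beta(t)\subseteq V(F)$ to every node $t$ of a tree. Every edge must lie in a bag, and the nodes whose bags contain a given vertex must form a non-empty subtree. The graph has \emph{treewidth} at most $k$ if the bags can be chosen to have at most $k+1$ vertices. After contracting the tree edges between equal bags, adjacent bags then share at most $k$ vertices.

The graph has \emph{generalised hypertreewidth} at most $k$ if the bags can be chosen so that each is covered by at most $k$ edges. Such a decomposition is \emph{pure} if each bag equals the union of its covering edges. The \emph{fractional edge cover number} of a vertex set is the least total weight of a non-negative edge weighting in which the edges at each vertex of the set have weight at least $1$ together.

\begin{observation}\label{obs:strand}
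A $k$-strand tree has treewidth at most $k$, and it has a pure generalised hypertree decomposition of width $k$.
\end{observation}
\begin{proof}
For the first claim, make every column a bag. Between adjacent columns $u$ and $v$, insert the bags $\{v_1,\dots,v_j,u_j,\dots,u_k\}$ for $j=1,\dots,k$. For the second claim, root $Z$ at a leaf. For every edge $uv$ of $Z$, take the union of the $k$ edges $u_jv_j$ as a bag, and attach it to the bag of the parent edge.
\end{proof}

\paragraph*{The Machine Model}
A RAM has a finite program, finitely many registers, and a memory of words that is addressed by words and is initially zero apart from the input. Its unit-cost instructions are loads, stores, comparisons, jumps, shifts, bitwise Boolean operations and the four arithmetic operations. On inputs of length $n$, the word length is $\gamma\lceil\log_2(n+2)\rceil^e$, where the integers $\gamma,e\geq1$ depend on the program. An \emph{algorithm} is a RAM with $e=1$; larger $e$ occurs only in Theorem~\ref{thm:RAM} and in the diagonalisation. A string is given by its length and one bit per memory cell. Graphs are given as edge lists, with any packing into words.

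\section{The Strand Construction and the Proof of Theorem~\ref{thm:graphs}}\label{sec:graphs}

\subsection{Technical set-up}
Fix a linear subspace $\cC\leq\KK^k$ whose projection onto any $d$ coordinates is a bijection. For $d=k$ this is $\KK^k$, and for $d=k-1$ we can take the tuples with sum zero. In general, we regard $\KK$ as a field and evaluate the polynomials of degree less than $d$ at $k$ distinct points. The field can be constructed by exhaustive search in time $\tO(2^\ell)$.

Let $\VV=\FF_2^2$, and let $\Lambda_0,\Lambda_1,\Lambda_2$ be its three one-dimensional subspaces. Any two of them have intersection $\{0\}$ and sum $\VV$. Put $b_0=0$ and fix $b_1\in\VV\setminus\{0\}$.

\begin{definition}[Network]
A \emph{network} consists of
\begin{itemize}
\item a simple graph $Q$, whose vertices are called \emph{types};
\item sets $D_{c,1},\dots,D_{c,k}\subseteq\KK$ for every type $c$;
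\item a \emph{shift} $\delta_\tau\in\cC$ and a subspace $N_\tau\leq\VV$ for every edge $\tau$ of $Q$;
\item two disjoint paths in $Q$, the \emph{tails} $0$ and $1$, with $2k+1$ edges each.
\end{itemize}
Tail $i$ starts at a type $o_i$, and only its last type may have edges outside the tail. On the tails, all sets $D_{c,j}$ are $\{0\}$, and all shifts and subspaces are zero.

The \emph{expansion} of the network is the following graph $\Gamma$. Its \emph{nodes} are the pairs $(c,a)$ with $a\in\cC\cap\prod_jD_{c,j}$. Two nodes $(c,a)$ and $(c',a')$ are joined by a \emph{$\tau$-edge} if $\tau=cc'$ is an edge of $Q$ and $a'=a+\delta_\tau$.
\end{definition}

\begin{definition}[Consistency]
A network is \emph{consistent} if there are non-empty sets $B_g\subseteq\VV$, one for each node $g$, such that $B_{(o_i,0)}=\{b_i\}$ for $i\in\{0,1\}$ and
\begin{equation}\label{eq:consistent}
B_g+N_\tau=B_h+N_\tau\qquad\text{for every $\tau$-edge $gh$ of $\Gamma$.}
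\end{equation}
\end{definition}
In a consistent network, $B_g=\{b_i\}$ for every node $g$ whose type is on tail $i$.

\subsection{From Cube Programs to Networks}

\begin{lemma}\label{lem:network}
From $\Pi$ one can compute in time $\tO(|\Pi|)$ a network with $O(|\Pi|/2^\ell)$ types and edges that is consistent if and only if $\Pi$ does not accept.
\end{lemma}
\begin{proof}
Identify $\KK^d$ with $\cC$ through the first $d$ coordinates. A box is extended to $k$ coordinates by factors $\KK$, except for the domains of $\Start$ and $\Goal$, which are extended by factors $\{0\}$.

Consider a rule $\rho$ of the form $P_1(a+\delta_1)\wedge P_2(a+\delta_2)\to P_3(a)$. The set $D_\rho$ of addresses at which it applies is a box. Introduce a predicate $P_\rho$ with domain $D_\rho$ and the two \emph{triples}
\[
\bigl(P_1(a+\delta_1),\,P_2(a+\delta_2),\,P_\rho(a)\bigr)
\quad\text{and}\quad
\bigl(P_\rho(a),\,P_\rho(a),\,P_3(a)\bigr),\qquad a\in D_\rho .
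\]
Every predicate becomes a type, so that its nodes are its atoms. For each of the two triples and each $i\in\{0,1\}$, add a \emph{gate} type with domain $D_\rho$. Connect it to the entry in position $r\in\{0,1,2\}$ by a path of two edges through a new type with domain $D_\rho$. The edge at the gate has zero shift and zero subspace. The other edge has the shift of that entry and the subspace $\Lambda_{(r+i)\bmod3}$. Finally, add tail $0$ ending at $\Start$ and tail $1$ ending at $\Goal$.

Condition~\eqref{eq:consistent} forces a middle node to have the same set as its gate node. It then says that a gate node and each of its three entries have the same set modulo the corresponding $\Lambda$.

Suppose that the network is consistent, and that two entries of an instance of a triple have the set $\{0\}$. The set of either gate node lies in two different subspaces $\Lambda$, so it is $\{0\}$. The two gates use different subspaces for the remaining entry, so its set is $\{0\}$ too. Starting from $\Start(0)$ and applying this to both triples of each rule, we find that every derivable atom has the set $\{0\}$. Since $\Goal(0)$ has the set $\{b_1\}$, the program does not accept.

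Conversely, suppose that $\Pi$ does not accept. Call an atom of $\Pi$ \emph{true} if it is derivable, and call $P_\rho(a)$ true if both premises of $\rho$ at $a$ are. Give true atoms the set $\{0\}$, give $\Goal(0)$ the set $\{b_1\}$, and give all other atoms the set $\VV$. The nodes of tail $i$ get $\{b_i\}$. In an instance of a triple, either all three entries are true or at most one entry has a set other than $\VV$. Here we use that $\Goal$ occurs in no premise.

If all three entries have the same set, give that set to the gate nodes. Otherwise, exactly one entry has a singleton $\{b\}$. Give each gate node the set $b+\Lambda$, where $\Lambda$ is the subspace it uses for that entry. The condition holds for this entry, and it holds for the other two because $b+\Lambda+\Lambda'=\VV$ for $\Lambda'\neq\Lambda$.
\end{proof}

\subsection{The Graphs $X_0$ and $X_1$}
We associate with a network a \emph{base graph} $G$. Each of its vertices has a set of possible \emph{values}, and each of its edges has a linear \emph{constraint}.

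\begin{definition}[Base graph]
The graph $G$ has five kinds of vertices.
\begin{itemize}
\item A \emph{cell} $(j,c,a)$ for every $j\in[k]$, type $c$ and $a\in D_{c,j}$. Its values are the elements of $\VV$.
\item A \emph{port} $(j,\tau)$ for every $j\in[k]$ and edge $\tau$ of $Q$. Its values are the elements of $\VV/N_\tau$.
\item A \emph{$\tau$-link} for every edge $\tau=cc'$ and every unordered pair of cells $(j,c,a)$, $(j,c',a+\delta_{\tau,j})$. Its values are the pairs $(y,y')\in(\VV/N_\tau)^2$. It is adjacent to these two cells, whose values must lie in the cosets $y$ and $y'$, respectively. It is also adjacent to the port $(j,\tau)$, whose value must be $y+y'$.
\item A \emph{hub} for every edge $\tau$. Its values are the tuples $(e_1,\dots,e_k)\in(\VV/N_\tau)^k$ with sum zero. It is adjacent to each port $(j,\tau)$, whose value must be $e_j$.
\item A \emph{terminal} for each $i\in\{0,1\}$. Its values are the tuples $(v_1,\dots,v_k)\in\VV^k$ with sum $b_i$. It is adjacent to each cell $(j,o_i,0)$, whose value must be $v_j$.
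\end{itemize}
Isolated cells are omitted. \emph{Strand $j$} consists of the cells $(j,c,a)$ and the links adjacent to them.
\end{definition}

The graph $G$ is bipartite, with the cells and ports on one side. Each of its edges meets at most one strand.

The vertices of $X_1$ are the pairs of a vertex of $G$ and one of its values. Two such pairs are adjacent if their vertices are adjacent in $G$ and their values satisfy the constraint. The graph $X_0$ is defined in the same way, with $b_1$ replaced by $0$. Both graphs have size $O(2^\ell(|V(Q)|+|E(Q)|))$. They have no isolated vertices, since for $k\geq2$ every value at one end of an edge of $G$ is compatible with some value at the other end.

A \emph{lift} of a homomorphism $\psi\colon F\to G$ is a homomorphism $F\to X_1$ whose composition with the projection $X_1\to G$ is $\psi$. The next lemma is the argument of Roberson~\cite{Roberson}.

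\begin{lemma}\label{lem:count}
For every graph $F$, we have $\homs(F,X_0)=\homs(F,X_1)$ if and only if every homomorphism $F\to G$ has a lift.
\end{lemma}
\begin{proof}
Fix $\psi\colon F\to G$. Its lifts are the solutions of a system of linear equations. The homomorphisms to $X_0$ that project to $\psi$ are the solutions of the associated homogeneous system. The second number is positive, and the first is equal to it or zero. Now sum over $\psi$.
\end{proof}

\subsection{Inconsistency Is Detected by a Strand Tree}

\begin{lemma}\label{lem:complete}
If the network is not consistent, then some homomorphism from a $k$-strand tree to $G$ has no lift.
\end{lemma}
\begin{proof}
Consider a finite tree $Y$ with a homomorphism $\varphi\colon Y\to\Gamma$. A \emph{solution} assigns some $s_y\in\VV$ to every $y\in V(Y)$, such that $s_y+s_{y'}\in N_\tau$ whenever $yy'$ is mapped to a $\tau$-edge, and $s_y=b_i$ whenever $\varphi(y)=(o_i,0)$.

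We first show that some such tree has no solution. Suppose otherwise. For a node $g$, let $B_g$ be the set of vectors that occur at the root in some solution of every rooted tree whose root is mapped to $g$. By gluing finitely many trees at their roots, we obtain one tree $Y_g$ whose possible root values are exactly $B_g$. Thus $B_g\neq\emptyset$, and $B_{(o_i,0)}=\{b_i\}$. For a $\tau$-edge $gh$, attaching $Y_h$ to a new root mapped to $g$ shows that $B_g\subseteq B_h+N_\tau$. By symmetry, \eqref{eq:consistent} holds, a contradiction.

Let $(Y,\varphi)$ have no solution. Its image contains both nodes $(o_i,0)$, since otherwise a constant assignment is a solution. We construct $F$ and $\psi$ from the following columns.
\begin{itemize}
\item For $y\in V(Y)$ with $\varphi(y)=(c,a)$, take a column mapped to the cells $(j,c,a_j)$. If $c=o_i$, attach to it a collapsed column mapped to terminal $i$.
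\item For an edge $yy'$ mapped to a $\tau$-edge, take a column adjacent to those of $y$ and $y'$, and map it to the $k$ links between their cells. Attach to it a column mapped to the ports $(j,\tau)$, and attach to the latter a collapsed column mapped to the hub of $\tau$.
\end{itemize}
Then $F$ is a $k$-strand tree. Given a lift of $\psi$, let $s_y$ be the sum of the values on the column of $y$. The link, port and hub constraints give $s_y+s_{y'}\in N_\tau$, and the terminals give $s_y=b_i$ where required. This would be a solution of $(Y,\varphi)$.
\end{proof}

\subsection{Consistency Implies Homomorphism Indistinguishability}
Throughout this subsection, the sets $B_g$ witness that the network is consistent. We first describe assignments that satisfy almost all constraints of $G$. We then show how to pass from one of them to another without changing the values on a separator.

\subsubsection{Sharings}
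A \emph{cut} $\theta$ consists of one edge from each tail. Deleting these edges splits off two paths $O_0\ni o_0$ and $O_1\ni o_1$ from $Q$. For $s\in\VV$ and a type $c$, put
\[
\sigma_c(\theta,s)=\begin{cases}b_i&\text{if }c\in O_i,\\ s&\text{if }c\notin O_0\cup O_1.\end{cases}
\]
The cut \emph{avoids} a set $S\subseteq V(G)$ if $S$ contains no link, port or hub of its two edges. As the tails have $2k+1$ edges, every set of at most $2k$ vertices is avoided by some cut.

\begin{definition}[Sharing]
A \emph{$(\theta,s)$-sharing} consists of \emph{shares} $s_{j,c}\in\VV$ and linear \emph{masks} $z_j\colon\KK\to\VV$, for $j\in[k]$ and all types $c$, such that
\[
\sum_j s_{j,c}=\sigma_c(\theta,s)\ \text{ for every type $c$},
\qquad
\sum_j z_j(a_j)=0\ \text{ for every $a\in\cC$}.
\]
It gives the cell $(j,c,a)$ the value $s_{j,c}+z_j(a)$. For $\tau=cc'$, it gives the port $(j,\tau)$ the value $s_{j,c}+s_{j,c'}+z_j(\delta_{\tau,j})+N_\tau$. Links and terminals receive the values determined by their cells. The hubs of edges outside $\theta$ receive the values determined by their ports.
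\end{definition}

The constraints between links and ports hold because the masks are linear. The ports of an edge $\tau=cc'$ outside $\theta$ have sum zero, because $\sigma_c(\theta,s)=\sigma_{c'}(\theta,s)$ and $\delta_\tau\in\cC$. The cells at terminal $i$ have sum $b_i$. Hence a $(\theta,s)$-sharing assigns legal values to any set that $\theta$ avoids, and it satisfies all constraints inside that set.

\subsubsection{Thin sets and anchors}
A set $T\subseteq V(G)$ is \emph{thin} if it is covered by at most $k$ edges of $G$. In particular, every set of at most $k$ vertices is thin. We say that $T$ \emph{sees} a cell if it contains that cell or a link adjacent to it. It \emph{sees the type $c$ in strand $j$} if it sees some cell $(j,c,a)$. A type is \emph{common} if $T$ sees it in every strand.

\begin{observation}\label{obs:thin}
Let $T$ be thin and meet every strand.
\begin{enumerate}
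\item In each strand, $T$ consists of a cell, a link, or a cell and an adjacent link. It contains no hub, and each of its ports is adjacent to one of its links.
\item Every common type $c$ has a unique \emph{address} $a\in\KK^k$ such that $T$ sees all cells $(j,c,a_j)$.
\item There are at most two common types. If there are two, then they form an edge $\tau$ of $Q$, the set $T$ contains a $\tau$-link in every strand, and the two addresses differ by $\delta_\tau$.
\end{enumerate}
\end{observation}
\begin{proof}
An edge of $G$ meets at most one strand. So the cover has exactly one edge for each strand, and this edge contains a vertex of $T$ in that strand. This gives the first item. The other two follow because a link is adjacent to exactly two cells, these have different types, and $Q$ is simple.
\end{proof}

\begin{definition}[Anchors]
Let $T$ be thin. A node $h=(c,a)$ of $\Gamma$ is an \emph{anchor} of $T$ if $T$ sees all cells $(j,c,a_j)$. For an anchor $h$, let $N(T,h)$ be the sum of the subspaces $N_\tau$ for which there is a strand $j$ in which $T$ contains a $\tau$-link but not the cell $(j,c,a_j)$.

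A node $g$ \emph{governs} $T$ if every anchor $h$ of $T$ either equals $g$ or is joined to $g$ by a $\tau$-edge with $N_\tau\subseteq N(T,h)$.
\end{definition}

The anchors of $T$ correspond to its common types whose address lies in $\cC$. If $g$ governs $T$, then~\eqref{eq:consistent} gives
\begin{equation}\label{eq:govern}
B_g+N(T,h)=B_h+N(T,h)\qquad\text{for every anchor $h$ of $T$.}
\end{equation}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $T$ be thin. Suppose that $g$ and $g'$ govern $T$, that $\theta$ and $\theta'$ avoid $T$, and that $s\in B_g$. Then every $(\theta,s)$-sharing has the same values on $T$ as some $(\theta',s')$-sharing with $s'\in B_{g'}$.
\end{lemma}
\begin{proof}
Once $s'$ is chosen, we have to change the sum of the shares of each type $c$ by
\[
\Delta_c=\sigma_c(\theta,s)+\sigma_c(\theta',s').
\]
Note that $\Delta_{o_0}=\Delta_{o_1}=0$, and that $\Delta_c=\Delta_{c'}$ for every edge $cc'$ outside $\theta\cup\theta'$.

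\medskip\noindent\textbf{Case 1: $T$ misses a strand $j$.}
Choose any $s'\in B_{g'}$ and add $\Delta_c$ to $s_{j,c}$ for every $c$. This affects only strand $j$ and the ports and hubs of $\theta\cup\theta'$. None of these vertices is in $T$.

\medskip
In the remaining cases, $T$ meets every strand. By Observation~\ref{obs:thin}, its values are preserved if we preserve the values of its cells and links and the shares of $o_0$ and $o_1$. Subject to this, it suffices to obtain the correct sum for the common types. Any other type with a wrong sum can afterwards be corrected in a strand in which $T$ does not see it. The types $o_i$ need no such correction.

\medskip\noindent\textbf{Case 2: $T$ meets every strand and has no anchor.}
Choose any $s'\in B_{g'}$. If there is no common type, we are done. Otherwise, the addresses of the common types lie in a single coset $a+\cC\neq\cC$. No common type is on a tail, as its address would be $0$. Hence $\Delta_c=s+s'$ for every common type $c$.

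Choose a linear map $\phi\colon\KK^k\to\VV$ that vanishes on $\cC$ and satisfies $\phi(a)=s+s'$. Write $\phi(u)=\sum_j\phi_j(u_j)$ with linear maps $\phi_j$. Replace each mask $z_j$ by $z_j+\phi_j$, and add $\phi_j(u)$ to $s_{j,c}$ for every cell $(j,c,u)$ that $T$ sees. There is at most one such cell for each pair $(j,c)$, so all these cells keep their values. The shares of $o_i$ do not change, since $\phi_j(0)=0$. The sum for each common type changes by $\phi(a)=s+s'$, as required.

\medskip\noindent\textbf{Case 3: $T$ has an anchor.}
Now every common type belongs to an anchor. If there are two anchors, joined by a $\tau$-edge, then each of the two spaces $N(T,h)$ is $\{0\}$ or $N_\tau$. So there is always an anchor $h_0$ with $N(T,h_0)\subseteq N(T,h)$ for all anchors $h$. Applying~\eqref{eq:govern} to $g$ and $g'$, we find $s'\in B_{g'}$ with $s+s'\in N(T,h_0)$.

We claim that $\Delta_c\in N(T,h)$ for every anchor $h=(c,a)$. If $c$ is on no tail, then $\Delta_c=s+s'$. If $c$ is on tail $i$, then $B_h=\{b_i\}$, so~\eqref{eq:govern} shows that $s$, $s'$ and $b_i$ are congruent modulo $N(T,h)$. The claim follows in both cases.

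We can therefore write $\Delta_c=\sum_jv_j$, where $v_j=0$ if $T$ contains the cell $(j,c,a_j)$, and otherwise $v_j\in N_\tau$ for the $\tau$-link of $T$ in strand $j$. For each anchor, add $v_j$ to $s_{j,c}$, taking all $v_j=0$ if $\Delta_c=0$. This changes no cell of $T$. It changes no link of $T$ either, because a $\tau$-link records its cells only modulo $N_\tau$.
\end{proof}

\begin{lemma}\label{lem:govern}
Let $S\subseteq V(G)$.
\begin{enumerate}
\item[(a)] If $S$ is thin, then some node governs all subsets of $S$.
\item[(b)] If $|S|\leq2k-d$, then some node governs all subsets of $S$ with at most $k$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) An anchor of a subset of $S$ is an anchor of $S$, so the claim is clear if $S$ has at most one anchor. Otherwise, $S$ has exactly two anchors $g$ and $h$, and they are joined by a $\tau$-edge. As $S$ contains at most one cell of strand $1$, we may assume that it does not contain the cell of $h$ in that strand. Every $T\subseteq S$ with anchor $h$ then contains the $\tau$-link of strand $1$ without this cell. Thus $N_\tau\subseteq N(T,h)$, and $g$ governs all subsets.

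(b) If none of the subsets in question has an anchor, any node will do. Otherwise, fix one such subset $T_0$ with an anchor $g=(c,a)$. Let $T$ be any such subset, and let $h=(c',a')$ be an anchor of $T$. Each of $T_0$ and $T$ consists of exactly one vertex per strand. Since $|S|\leq2k-d$, they have the same vertex in at least $d$ strands.

If $c=c'$, then the codewords $a$ and $a'$ agree in $d$ coordinates, and so $g=h$. If $c\neq c'$, then the shared vertices are $\tau$-links for $\tau=cc'$. The codewords $a+\delta_\tau$ and $a'$ agree in $d$ coordinates and are therefore equal. So $gh$ is a $\tau$-edge. As $T$ contains a $\tau$-link that is its only vertex in that strand, $N_\tau\subseteq N(T,h)$.
\end{proof}

\begin{lemma}\label{lem:sound}
Suppose that the network is consistent and that $F$ has a tree decomposition as in (a) or (b) of Theorem~\ref{thm:graphs}. Then every homomorphism $\psi\colon F\to G$ has a lift.
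\end{lemma}
\begin{proof}
For a tree node $t$, put $S_t=\psi(\beta(t))$. For a tree edge $tt'$, put $T_{tt'}=\psi(\beta(t)\cap\beta(t'))$.

In case (a), mapping a fractional edge cover of $\beta(t)$ along $\psi$ gives a fractional edge cover of $S_t$ of weight less than $k+1$. The incidence matrix of the bipartite graph $G$ is totally unimodular, so there is an optimal cover that is integral. Hence $S_t$ is thin. In case (b), we have $|S_t|\leq2k-d$ and $|T_{tt'}|\leq k$.

In both cases, the sets $T_{tt'}$ are thin, and Lemma~\ref{lem:govern} gives a node $g_t$ that governs $T_{tt'}$ for all neighbours $t'$ of $t$. As $|S_t|\leq2k$, there is also a cut $\theta_t$ that avoids $S_t$.

We choose for every $t$ a $(\theta_t,s_t)$-sharing with $s_t\in B_{g_t}$. At the root, take any such sharing, for example one with zero masks. Passing from a node $t$ to a child $t'$, Lemma~\ref{lem:transfer} provides a sharing with the same values on $T_{tt'}$.

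Give $v\in V(F)$ the value of $\psi(v)$ in the sharing of any bag that contains $v$. This is well defined, since these bags form a subtree. Every edge of $F$ lies in a bag, and the sharing of that bag satisfies its constraint.
\end{proof}

\subsection{Putting the pieces together}
\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Compute the network of Lemma~\ref{lem:network} and its graphs $X_0$ and $X_1$. They have size $O(|\Pi|)$ and can be written down in time $\tO(|\Pi|)$; the expansion $\Gamma$ is never constructed. By Lemma~\ref{lem:count}, the first property follows from Lemma~\ref{lem:complete}, and the second from Lemma~\ref{lem:sound}.
\end{proof}

\section{Random Access and the Proof of Theorem~\ref{thm:RAM}}\label{sec:RAM}

Fix $M$ and an input $x=x_0\cdots x_{n-1}$, and put $x_t=0$ for $t\geq n$. In this section, \emph{small} means polylogarithmic in $n$. Every small circuit below computes an explicit polynomial-time function of its small input and can be constructed in polylogarithmic time. We write $L=d\ell$ and identify $\KK^d$ with the $L$-bit integers, the last coordinate holding the least significant bits. To distinguish it from integer addition, we write $\oplus$ for addition in $\KK^d$.

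\subsection{Reading every record at most once}

\begin{lemma}\label{lem:records}
One can choose $\ell$ with $n\leq2^\ell=\tO(n)$, a small word $r_0$, and small circuits $p$ and $f$, such that the following process simulates $M$ on $x$. In step $t=0,1,\dots$, the \emph{request} $p_t=p(r_t)$ lies in $\{0,\dots,t\}\cup\{2^{L-1}+t\}$, and the next \emph{record} is
\[
r_{t+1}=\begin{cases}f(r_t,r_{p_t})&\text{if }p_t\leq t,\\ f(r_t,x_t)&\text{if }p_t=2^{L-1}+t.\end{cases}
\]
The record $r_t$ contains $t$, and the requests are pairwise distinct. After fewer than $2^{L-1}$ steps, the process stops at a record marked as final. Some record begins with the bit $1$ if and only if $M$ accepts.
\end{lemma}
\begin{proof}
Let $W$ be the word length of $M$. Represent its memory by a binary trie of depth $W$, in which absent subtrees stand for zeros. Each trie node is stored in a record of its own. An inner node consists of the record numbers of its children, and a leaf consists of a memory word. In addition, every record contains the current control state: the time, the program counter, the registers, the record number of the root, and a buffer for one path of the trie.

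For a load or a store, request the existing nodes on the path to the address, from the root downwards. Then write a new copy of the whole path, from the leaf upwards and one node per step. The nodes just requested are no longer reachable from the root, so they are never requested again. A step that needs no earlier record requests $2^{L-1}+t$.

To initialise the memory, the first $n$ steps copy $x_t$ into $r_{t+1}$. These records store no trie nodes. Each of them is then requested once, and its bit is inserted into the trie. The first bit of a record is set only when $M$ has accepted.

Every instruction of $M$ and every input bit costs $O(W)$ steps. The total is $\tO(n^d)$, which is less than $2^{d\ell-1}$ for a suitable $\ell$ with $n\leq2^\ell=\tO(n)$.
\end{proof}

\subsection{Routing the requests through the cube}
A \emph{register program} has a small number of \emph{sorts} and \emph{instructions}. For each sort $R$ and each $L$-bit address $a$, there is a \emph{register} $(R,a)$, which can hold words of a fixed small length. An instruction consists of sorts $R,R_1,R_2$, shifts $\delta_1,\delta_2$, and a small circuit that computes a partial function $\Phi$, with one output bit saying whether $\Phi$ is defined. Its meaning, for every $a$, is as follows:
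\begin{quote}
if $(R_1,a\oplus\delta_1)$ holds $u_1$, $(R_2,a\oplus\delta_2)$ holds $u_2$, and $\Phi(a,u_1,u_2)$ is defined, then $(R,a)$ holds $\Phi(a,u_1,u_2)$.
\end{quote}
The two source registers may coincide. Initially, $(\Rec,0)$ holds $r_0$, and every $(\Inp,a)$ holds $x_a$, padded with zeros. The \emph{contents} of the program are the least set of statements that includes the initial ones and is closed under the instructions. The program is \emph{single-valued} if no register holds two different words.

\begin{lemma}\label{lem:routing}
There is a single-valued register program in which $(\Rec,t)$ holds $r_t$ for every record $r_t$ of Lemma~\ref{lem:records}, and the other registers of sort $\Rec$ hold nothing.
\end{lemma}
\begin{proof}
Step $t$ is performed by a token that travels from address $t$ to address $p_t$ and back. For $0\leq i\leq L$, let $u_i(t)$ consist of the $i$ leading bits of $p_t$, and let
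\[
\rho_i(t)=|\{t'<t\mid u_i(t')=u_i(t)\}|.
\]
Since the requests are distinct, $\rho_i(t)<2^{L-i}$. Let $A_i(t)$ be the address consisting of $u_i(t)$ followed by the $L-i$ bits of $\rho_i(t)$. Then $A_0(t)=t$ and $A_L(t)=p_t$.

For $i<L$ and $0\leq h<L-i$, obtain $A_{i,h}(t)$ from $A_i(t)$ by replacing its $h$ lowest bits with those of $\rho_{i+1}(t)$. Let $b$ be the last bit of $u_{i+1}(t)$. Part $i$ of the \emph{route} of step $t$ is
\[
(\Lev_i,A_i(t)),\ (\Mov_{i,b,0},A_{i,0}(t)),\ \dots,\ (\Mov_{i,b,L-i-1},A_{i,L-i-1}(t)).
\]
The route consists of the parts $0,\dots,L-1$, followed by $(\Lev_L,p_t)$. Consecutive addresses on it differ in at most one bit. The next claim is the packing property of the butterfly network~\cite{Leighton}.

\begin{claim}
The routes of two steps $t<t'$ have no register in common.
\end{claim}
\begin{proof}
Each map $A_i$ is injective, which settles the sorts $\Lev_i$. Suppose that the routes meet in a register of sort $\Mov_{i,b,h}$. Then $u_{i+1}(t)=u_{i+1}(t')$, and $\rho_i(t)$ and $\rho_i(t')$ agree outside their $h$ lowest bits. It follows that
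\[
0<\rho_{i+1}(t')-\rho_{i+1}(t)\leq\rho_i(t')-\rho_i(t)<2^h .
\]
So $\rho_{i+1}(t)$ and $\rho_{i+1}(t')$ differ in their $h$ lowest bits, a contradiction.
\end{proof}

We now describe the intended contents. Unless $r_t$ is final, the token of step $t$ leaves $(\Rec,t)$, and a copy of it is stored in each register on its route. It carries $r_t$ and the numbers $\rho_i(t)$ computed so far, starting with $\rho_0(t)=t$.

In $(\Lev_i,A_i(t))$ with $i<L$, the token also stores two counters. They count the steps $t'\leq t$ whose request begins with $u_i(t)0$ and with $u_i(t)1$, respectively. If $\rho_i(t)=0$, the counters are determined by $p_t$. Otherwise, they are obtained by incrementing one of the counters in $(\Lev_i,A_i(t)-1)$, which lies on the route of an earlier step. The counters determine $\rho_{i+1}(t)$. Thus the token always determines its next register.

Every sort used on the routes has a twin sort for the way back. On moving from $(\Lev_L,p_t)$ to its twin, the token reads $(\Rec,p_t)$ if $p_t\leq t$, and it reads $(\Inp,p_t\oplus2^{L-1})$ otherwise. It then retraces its route through the twin registers. From the twin of $(\Lev_0,t)$, it writes $r_{t+1}$ to $(\Rec,t+1)$.

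Each of these moves reads the token and at most one further register. The source and target addresses differ, under $\oplus$, by zero, by a single bit, or by a word $0\cdots01\cdots1$. The last case covers the addition and subtraction of $1$. There are $O(L^2)$ sorts and $O(L)$ such shifts. For every combination of sorts and shifts, we include one instruction. Its function is defined precisely if the token, or non-final record, in its first source calls for a move with these sorts and shifts, and it returns the result of that move.

By the claim, the intended contents place at most one word in each register. They are closed under the instructions, because an instruction can only perform the next move of a token. So they include the actual contents. Conversely, induction on $t$ and along the journey of the token shows that all intended contents are derived.
\end{proof}

\subsection{From registers to atoms}
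\begin{proof}[Proof of Theorem~\ref{thm:RAM}]
We translate the register program of Lemma~\ref{lem:routing}. Predicates have domain $\KK^d$ unless stated otherwise, and a rule with one premise is expressed by repeating that premise.

The rules $\Start(a)\to\mathsf{All}(a)$ and $\mathsf{All}(a\oplus2^i)\to\mathsf{All}(a)$, for $i<L$, derive $\mathsf{All}$ everywhere. For a box $D$, a predicate $P$ with domain $D$ and the rule $\mathsf{All}(a)\to P(a)$ is derived exactly on $D$. In this way we can test each address bit. We can also test $x_a$, since $\{a\mid x_a=1\}$ is a box and its complement is a union of $d$ boxes.

For each sort $R$, bit position $i$ and bit $b$, introduce a predicate $R_{i,b}$. The atom $R_{i,b}(a)$ is meant to say that $(R,a)$ holds a word whose $i$th bit is $b$. The initial contents are derived from $\Start$, $\mathsf{All}$ and the tests of $x_a$.

For each instruction, introduce predicates $q_0$ and $q_1$ for every gate $q$ of its circuit. We assume that the gates are binary, and that the gate indicating definedness is reachable from an input bit of each source register; the latter can be arranged by adding redundant gates. An input gate copies an address test or a shifted atom of a source register. Every other gate has one rule for each row of its truth table. Finally, derive $R_{i,b}(a)$ from the two atoms saying that the function is defined and that its $i$th output bit is $b$.

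By induction on derivations, every derived atom $R_{i,b}(a)$ has its intended meaning, and a derived atom $q_b(a)$ implies that the source registers feeding $q$ hold words on which $q$ evaluates to $b$. Single-valuedness is used here: all bits derived for one register belong to the same word. Conversely, by induction on the contents, all bits of every word held by a register are derived.

It remains to add the rules $\Rec_{1,1}(a)\to\mathsf{Acc}(a)$, $\mathsf{Acc}(a\oplus2^i)\to\mathsf{Acc}(a)$ for $i<L$, and $\mathsf{Acc}(a)\to\Goal(a)$. The cube program accepts if and only if some record begins with $1$. It has a small number of predicates and rules, and each table has length $2^\ell=\tO(n)$. So it has size $\tO(n)$ and can be constructed in time $\tO(n)$.
\end{proof}

\subsection{Putting all the pieces together}
The last ingredient is the classical clocked diagonalisation.

\begin{lemma}\label{lem:diagonal}
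Let $d\geq2$. Suppose that every language decided in time $\tO(n^d)$ by a RAM with polylogarithmic word length reduces to a problem $\mathcal P$ in time $\tO(n)$. Then $\mathcal P$ requires time $\tOm(m^d)$.
\end{lemma}
\begin{proof}
Define a RAM $U$ as follows. On an input $x$ of length $n$, it reads a self-delimiting description of an algorithm from the first $\lfloor\log_2n\rfloor$ bits, with the word-length constant $\gamma$ written in unary. If there is no such description, it rejects. Otherwise it simulates that algorithm on $x$ for $n^d$ steps, and it accepts if and only if the algorithm has rejected by then. The machine $U$ has word length $O(\log^2n)$ and runs in time $\tO(n^d)$. For every sufficiently large $n$, an algorithm that decides the language of $U$ needs more than $n^d$ steps on its own description padded to length $n$.

Fix a reduction from this language to $\mathcal P$, and a constant $c$ such that its outputs have size at most $n(\log n)^c$ for large $n$. Consider any algorithm for $\mathcal P$, and let $T(m)$ be its worst-case time on inputs of size at most $m$. For large $m$, put $n=\lfloor m/(\log m)^c\rfloor$, so that $n(\log n)^c\leq m$.

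The composition of the reduction with this algorithm is again an algorithm: the second part uses fresh memory and imitates its own word length by masking, at constant cost per step. Hence $n^d<\tO(n)+O(T(m))$. As $d\geq2$, this gives $T(m)>m^d/(\log m)^{cd+1}$ for all sufficiently large $m$.
\end{proof}

In the following proofs, the finitely many inputs of length less than $k$ are mapped to fixed instances, so that Theorem~\ref{thm:RAM} guarantees $2^\ell\geq k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compose Theorems~\ref{thm:RAM} and~\ref{thm:graphs} with $d=k$. If $M$ accepts, then $X_0$ and $X_1$ are distinguished by a $k$-strand tree. This pattern is connected, and it has generalised hypertreewidth at most $k$ by Observation~\ref{obs:strand}. If $M$ rejects, then condition (a) shows that no pattern of generalised hypertreewidth at most $k$ distinguishes them. By Theorem~\ref{thm:source}, $k$-RCR distinguishes the graphs if and only if $M$ accepts. This proves hardness, and Lemma~\ref{lem:diagonal} gives the lower bound. The upper bound was noted in Section~\ref{sec:rcr}.
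\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WL}]
Compose the same theorems with $d=k-1\geq2$. A $k$-strand tree has treewidth at most $k$. Conversely, every graph of treewidth at most $k$ satisfies condition (b), because $2k-d=k+1$. By Theorem~\ref{thm:DGR}, $k$-WL distinguishes $X_0$ and $X_1$ if and only if $M$ accepts. Now apply Lemma~\ref{lem:diagonal}.
\end{proof}

\appendix
\section{Further Relaxations and the Proof of Theorem~\ref{thm:further}}\label{app:further}
For each problem we give a reduction from cube programs whose dimension $d$ is the claimed exponent. The lower bound then follows from Theorem~\ref{thm:RAM} and Lemma~\ref{lem:diagonal}.

\paragraph*{The fractional variant}
By~\cite{ACGLRS}, $k$-frac-RCR-equivalence is homomorphism indistinguishability over the connected structures with a pure fractional hypertree decomposition of width at most $k$. This class contains the $k$-strand trees by Observation~\ref{obs:strand}, and its members satisfy condition (a). So Theorem~\ref{thm:graphs} applies with $d=k$.

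\paragraph*{Existential games}
Duplicator wins the existential $(k+1)$-pebble game on $(\cA,\cB)$ if and only if every structure of treewidth at most $k$ that has a homomorphism to $\cA$ has one to $\cB$~\cite{DKV}. The same holds for the existential $k$-cover game and generalised hypertreewidth at most $k$~\cite{CD}.

For fixed $k$, only finitely many kinds of value sets and constraints occur in our base graphs. Let $\cB_k$ be the disjoint union of these value sets, with one binary relation for each kind of constraint. Let $\cA$ be $G$, with each edge oriented and placed in the relation of its constraint.

If the network is consistent, take a structure of the relevant width with a homomorphism to $\cA$. Lemma~\ref{lem:sound} lifts the induced homomorphism from its Gaifman graph to $G$, and the values of the lift form a homomorphism to $\cB_k$. Here we use $d=k$ for the cover game and $d=k-1$ for the pebble game.

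If the network is not consistent, take $F$ and $\psi$ from Lemma~\ref{lem:complete}, and give each edge of $F$ the orientation and relation of its image. This structure maps to $\cA$. It does not map to $\cB_k$, as that would give a lift of $\psi$. Putting $p=k+1$ in the case of the pebble game, we obtain the second and third items.

\paragraph*{The Lasserre hierarchy}
A $(t,t)$-bilabelled graph has $t$ in-labels and $t$ out-labels on not necessarily distinct vertices. It is \emph{atomic} if every vertex is labelled. Parallel composition identifies the equally labelled vertices of two such graphs. Series composition identifies the out-labelled vertices of the first with the in-labelled vertices of the second, and keeps the remaining labels. Let $\mathcal L_t^+$ be the class generated from the atomic graphs by these two operations and by permutations of the $2t$ labels. Roberson and Seppelt~\cite{RS} proved that the level-$t$ relaxation with non-negativity constraints is feasible if and only if the two graphs are homomorphism indistinguishable over the graphs underlying $\mathcal L_t^+$.

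We apply Theorem~\ref{thm:graphs} with $k=2t$ and $d=t$. By induction, every member of $\mathcal L_t^+$ has a decomposition as in (b) whose root bag is its set of labelled vertices. An atomic graph needs one bag. For a composition, form a bag from the labelled vertices of both operands; after the identifications, it has at most $3t=2k-d$ vertices. Join it to the two old root bags and to a new root bag. Each of these three has at most $2t$ vertices.

It remains to see that every $2t$-strand tree underlies a member of $\mathcal L_t^+$. Root it at a column that is not collapsed, and build it from the leaves upwards, with the labels on the current column. A single column, collapsed or not, is atomic. To move one label to a new neighbour of its vertex, permute it into an out-position. Then compose in series with the atomic graph in which the in-label and out-label of that position are adjacent, while those of every other position coincide. Doing this for all labels moves to the parent column. Subtrees that meet in a column are joined by parallel composition. This proves the fourth item.\qed

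\end{document}
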